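\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\sch}{{\mathcal S}(\R^d)}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\jx}{\langle\xi\rangle}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{exam}{Example}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\title{Sharp commutator estimates for convex and semiconvex symbols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Calder\'on's commutator theorem holds for every convex Lipschitz symbol, in every dimension. More precisely, if $\sigma$ is such a symbol and $a$ is a real Lipschitz function, the norm of $[\sigma(D),a]$ on $L^2(\R^d)$ is equivalent to the supremum of the Poisson bracket of $\sigma$ and $a$, with constants depending only on $d$. Without convexity the commutator may be unbounded, even for a $C^1$ symbol. We also obtain estimates of Kato-Ponce and Calder\'on-Coifman-Meyer type under a one-sided bound of order $1+\alpha$ on the second differences of the symbol. They hold for all $\alpha>0$ and fail for $\alpha=0$.

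\medskip\noindent
\emph{Key words:} commutator estimates, symbols of limited smoothness, convex functions, Bellman functions.
\end{abstract}

\section{Introduction}

\subsection{Setting and main results}

The energy method for equations with Lipschitz coefficients rests on Calder\'on's estimate \cite{Calderon,CM}: for a smooth symbol $\sigma(\xi)$ of order one,
\begin{equation}\label{cal}
 \big|[\sigma(D),a]u\big|_2\leq C(\sigma)\,|\nabla a|_\infty|u|_2 .
\end{equation}
For symbols of order $m$, its counterparts are the Kato-Ponce estimate \cite{KP,Taylor}
\begin{equation}\label{kp}
 \big|[\sigma(D),a]u\big|_2\leq C(\sigma)\big(|\nabla a|_\infty|u|_{H^{m-1}}+|a|_{H^m}|u|_\infty\big)\qquad(m>0)
\end{equation}
and the Calder\'on-Coifman-Meyer estimate
\begin{equation}\label{ccm}
 \big|[\sigma(D),a]u\big|_{H^s}\leq C(\sigma)\,|\nabla a|_{H^{t_0}}|u|_{H^{s+m-1}}
 \qquad\big(t_0>d/2;\ \ s,\,s+m\in(-t_0,t_0+1]\big).
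\end{equation}
In nonlinear problems the symbol is not fixed, and one has to know what $C(\sigma)$ is. With the water waves equations in view, Lannes \cite{Lannes} bounded the constants of (\ref{kp}) and (\ref{ccm}) by explicit seminorms, which involve $d+[d/2]+2$ derivatives of $\sigma$.

The principal symbol of $i[\sigma(D),a]$ is the Poisson bracket
\[
 \{\sigma,a\}(x,\xi)=\nabla\sigma(\xi)\cdot\nabla a(x),
\]
so one would like to take $C(\sigma)\sim|\nabla\sigma|_\infty$ in (\ref{cal}). The question was raised by Davies \cite[footnote to Problem 5.7.2]{Davies}. Frank \cite{Frank} has recently shown that the answer is negative, although analogous estimates hold in the Schatten classes. On the other hand, many natural symbols are Lipschitz and not $C^1$: the characteristic roots of a hyperbolic system with variable multiplicities, a general norm, the absolute value of a smooth symbol. For these, one has to look for a structural property that can replace smoothness.

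The available methods reach only special cases. Superposing one-dimensional commutators, as in \cite{Calderon}, treats the symbols $\int|e\cdot\xi-c|\,d\nu(e,c)$, where $|e|=1$ and $\nu$ is a finite measure. This covers convex symbols when $d=1$ and norms when $d=2$, but not all norms when $d\geq3$. The theory of commutators with rough kernels (see \cite{CHT} and its references) requires a homogeneous kernel that is integrable on the sphere. The theory of operator Lipschitz functions \cite{AP} allows no corner at all, by McIntosh's counterexample \cite{McIntosh}. We show here that convexity is enough.

\medskip\noindent
{\bf Convex symbols} (see Th.~\ref{thconv}). If $\sigma:\R^d\to\R$ is convex and Lipschitz, then for every real Lipschitz function $a$,
\begin{equation}\label{main}
 |\{\sigma,a\}|_{L^\infty(\R^{2d})}\leq\big\|[\sigma(D),a]\big\|_{L^2\to L^2}\leq C_d\,|\{\sigma,a\}|_{L^\infty(\R^{2d})}.
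\end{equation}
This determines the norm of the commutator up to a dimensional factor. Exchanging $x$ and $\xi$, one sees that Davies' question has a positive answer as soon as either function is convex. To our knowledge, even the boundedness of the commutator is new for every $d\geq2$. It implies a Calder\'on theorem for the Fourier projection onto an arbitrary convex set (Cor.~\ref{corproj}).

\medskip\noindent
{\bf Kato-Ponce and Calder\'on-Coifman-Meyer estimates} (see Th.~\ref{thsemi}). Let $\sigma$ be real, with $|\sigma|\lesssim\jx^m$ and $|\nabla\sigma|\lesssim\jx^{m-1}$. Then (\ref{cal})--(\ref{ccm}) hold as soon as, for some $\alpha>0$,
\begin{equation}\label{oneside}
 \sigma(\xi+\zeta)+\sigma(\xi-\zeta)-2\sigma(\xi)\geq-C\jx^{m-1-\alpha}|\zeta|^{1+\alpha}\qquad(|\zeta|\leq\jx/2).
\end{equation}
No upper bound is imposed on the second differences. The class is therefore stable under suprema of arbitrary bounded families.

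\medskip\noindent
{\bf Optimality} (see Prop.~\ref{propopt}). One cannot take $\alpha=0$ in (\ref{oneside}). When $d\geq2$, convexity cannot be replaced by the condition that the Hessian be a finite measure, and $L^2$ cannot be replaced by any other $L^q$. In particular, the commutators in (\ref{main}) are in general not Calder\'on-Zygmund operators.

\medskip
The proof cuts the frequency space repeatedly into convex cells. The shape of each cell is dictated by the values that $\nabla\sigma$ takes on its parent. At each step the coefficient $a$ is averaged at the dual scale, and the resulting error is absorbed by a quadratic energy, as in the Bellman function proof of the Carleson embedding theorem \cite{NT}. What remains is summable along every branch of the tree of cells, and this is where convexity is used. For that step we borrow two ideas from the theory of online algorithms. The first is that the Steiner point travels a bounded distance along nested convex sets \cite{BKLLS}. The second is to measure progress by the volumes of all the parallel bodies of a convex set \cite{PS,LPS}.

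Section~\ref{sectsymb} introduces the symbols and contains the geometric part of the argument. Section~\ref{sectoper} proves the commutator estimate for bounded frequencies. The main theorems are deduced in Section~\ref{sectcomm}.

\medskip\noindent
{\bf Notations.} {\bf i.} $B$ is the closed unit ball of $\R^d$, $D=-i\nabla$, $\jx=(1+|\xi|^2)^{1/2}$ and $\Lambda=\langle D\rangle$. The Fourier transform is unitary, and $\Sp u$ is the support of $\widehat u$.\\
{\bf ii.} We write $\delta^2_\zeta\sigma(\xi)=\sigma(\xi+\zeta)+\sigma(\xi-\zeta)-2\sigma(\xi)$.\\
{\bf iii.} Unless otherwise stated, $C$ and the constants in $\lesssim$ and $\sim$ depend only on $d$ and on the indices $\alpha,m,s,t_0$.\\
{\bf iv.} For $\sigma$ and $a$ of polynomial growth, the commutator is the form
\[
 ([\sigma(D),a]u,v)=(au,\overline\sigma(D)v)-(\sigma(D)u,\overline av),\qquad u,v\in\sch,
\]
where $(u,v)=\int u\overline v$. Its norm on $L^2$ is written $\|[\sigma(D),a]\|$. This norm is lower semicontinuous under locally uniform convergence of $\sigma$ and $a$ with a common polynomial bound. For real $\sigma$ and $a$ the form is skew-Hermitian, and its value at $(u,u)$ is $2i\im(au,\sigma(D)u)$.

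\subsection{Some classical tools}

Fix a radial nonincreasing $\psi\in C_0^\infty(\R^d)$, equal to $1$ on $\frac12B$ and supported in $B$. Put $\varphi_{-1}=\psi$ and $\varphi_j=\psi(2^{-j-1}\cdot)-\psi(2^{-j}\cdot)$ for $j\geq0$. Carleson's inequality \cite[Ch.~II, \S2 and Ch.~IV, \S4]{Stein} states that, for fixed $\vartheta\in C_0^\infty(\R^d\setminus\{0\})$,
\begin{equation}\label{carleson}
 \sum_j\big|\big(\vartheta(2^{-j}D)g\big)\big(\psi(2^{3-j}D)u\big)\big|_2^2\leq C_\vartheta|g|_\infty^2|u|_2^2 .
\end{equation}

For a compact convex set $K$, let $h_K(\zeta)=\max_{q\in K}q\cdot\zeta$ be its support function and $w_K(\zeta)=h_K(\zeta)+h_K(-\zeta)$ its width. If $K$ has nonempty interior, John's theorem \cite{Schneider} provides a positive definite matrix $\Gamma=\Gamma(K)$ such that $\Gamma^2B\subset K-K\subset\sqrt d\,\Gamma^2B$. Equivalently,
\begin{equation}\label{john}
 |\Gamma^2\zeta|\leq w_K(\zeta)\leq\sqrt d\,|\Gamma^2\zeta| .
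\end{equation}
If $K\subset2B$, then $\|\Gamma\|\leq2$. Since the square root is monotone on positive matrices, (\ref{john}) also gives
\begin{equation}\label{mono}
 K'\subset K\quad\Longrightarrow\quad|\Gamma(K')\zeta|\leq d^{1/4}|\Gamma(K)\zeta| .
\end{equation}
Finally, for $\zeta\neq0$, $c\in\R$ and $t>0$,
\begin{equation}\label{slab}
 \vol\{q\in K:\ |q\cdot\zeta-c|\leq t\}\leq\frac{2dt}{w_K(\zeta)}\vol K .
\end{equation}
Indeed, take $|\zeta|=1$. Given a section of $K$ orthogonal to $\zeta$, the set $K$ contains the two cones over it whose vertices maximize and minimize $q\cdot\zeta$. Every such section thus has area at most $d\vol K/w_K(\zeta)$.

\section{Symbols}\label{sectsymb}

\subsection{Semiconvex symbols}

\begin{defn}\label{defclass}
Let $m\in\R$ and $0<\alpha\leq1$. For a real, locally Lipschitz symbol $\sigma$, let $N^m_\alpha(\sigma)$ be the least $N$ such that
\begin{itemize}
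\item $|\sigma(\xi)|\leq N\jx^m$ and $|\nabla\sigma(\xi)|\leq N\jx^{m-1}$ almost everywhere;
\item $\delta_\zeta^2\sigma(\xi)\geq-N\jx^{m-1-\alpha}|\zeta|^{1+\alpha}$ whenever $|\zeta|\leq\jx/2$.
\end{itemize}
The class $\cC^m_\alpha$ consists of the sums $\sigma=\sum_{l=0}^3i^l\sigma_l$ with $N^m_\alpha(\sigma_l)<\infty$. The norm $\|\sigma\|_{m,\alpha}$ is the infimum of $\sum_lN^m_\alpha(\sigma_l)$ over such decompositions.
\end{defn}

\begin{exam}\label{exsymb}
{\bf i.} Convex Lipschitz functions belong to $\cC^1_1$. For $m\geq1$, the $m$-th power of any norm belongs to $\cC^m_1$.\\
{\bf ii.} If $|\partial^\beta\sigma|\lesssim\jx^{m-|\beta|}$ for $|\beta|\leq2$, then $\sigma\in\cC^m_1$.\\
{\bf iii.} For any family of real symbols, $N^m_\alpha(\sup_\iota\sigma_\iota)\leq\sup_\iota N^m_\alpha(\sigma_\iota)$. Hence $|\sigma|\in\cC^m_1$ for real $\sigma$ as in ii, however degenerate its zero set may be. The same is true of the largest eigenvalue of a smooth Hermitian matrix symbol, uniformly in the size of the matrix.\\
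{\bf iv.} Let $\lambda_1(\xi)\geq\dots\geq\lambda_n(\xi)$ be the roots of a homogeneous hyperbolic polynomial. The sums $\lambda_1+\dots+\lambda_k$ are convex \cite{BGLS}, so that $\lambda_k\in\cC^1_1$ for all $k$.
\end{exam}

\begin{lem}\label{lemprod}
Let $\phi\geq0$ satisfy $|\partial^\beta\phi|\lesssim\jx^{m'-|\beta|}$ for $|\beta|\leq2$. Then $N^{m+m'}_\alpha(\phi\sigma)\leq C_{m'}N^m_\alpha(\sigma)$.
\end{lem}
\begin{proof}
Write
\[
 \delta^2_\zeta(\phi\sigma)=\phi\,\delta^2_\zeta\sigma+\sigma\,\delta_\zeta^2\phi+\sum_\pm\big(\phi(\cdot\pm\zeta)-\phi\big)\big(\sigma(\cdot\pm\zeta)-\sigma\big).
\]
The first term has the required lower bound because $\phi\geq0$. For $|\zeta|\leq\jx/2$, the others are $O(N^m_\alpha(\sigma)\jx^{m+m'-2}|\zeta|^2)$. The bounds on $\phi\sigma$ and its gradient are clear.
\end{proof}

After localization and rescaling, we shall be left with real symbols such that
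\begin{equation}\label{H}
 |\nabla\sigma|_\infty\leq1,\qquad\delta^2_\zeta\sigma(\xi)\geq-|\zeta|^{1+\alpha}\quad\text{for all }\xi,\zeta\in\R^d .
\end{equation}
These conditions are preserved by mollification. If $\sigma\in C^1$, they imply
\begin{equation}\label{subgrad}
 \sigma(\eta)\geq\sigma(\xi)+\nabla\sigma(\xi)\cdot(\eta-\xi)-C|\eta-\xi|^{1+\alpha}.
\end{equation}
To see this, put $\zeta=\eta-\xi$ and $g(t)=(\sigma(\xi+t\zeta)-\sigma(\xi))/t$. Then $g(t)-g(t/2)\geq-t^\alpha|\zeta|^{1+\alpha}$, and it suffices to sum over $t=1,\frac12,\frac14,\dots$

\subsection{Trees of frequency cells}

We need a point of $K$, and a substitute for the matrix $\Gamma(K)$, which have bounded variation when $K$ shrinks. They are constructed in Appendix~\ref{appsel}.

\begin{prop}\label{propsel}
To each compact convex set $K\subset2B$ with nonempty interior, one can associate a point $p(K)\in K$ and a symmetric matrix $M(K)$ in such a way that:\\
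{\bf i.} $M(K)\geq C^{-1}\Gamma(K)$, and $|M(K)\zeta|\leq C|\Gamma(K)\zeta|$ for all $\zeta$;\\
{\bf ii.} for every decreasing sequence $(K_k)$ of such sets,
\[
 \sum_k\big(|p(K_{k+1})-p(K_k)|+\|M(K_{k+1})-M(K_k)\|\big)\leq C .
\]
\end{prop}

In the rest of this section, $\sigma\in C^1(\R^d)$ satisfies (\ref{H}).

\begin{defn}\label{deftree}
Consider an infinite rooted tree in which each node has finitely many children. Suppose that each node $\theta$ carries a nonempty compact convex \emph{cell} $Q_\theta\subset B$, which is the union of the cells of its children. For $\theta$ of generation $k\geq0$, set
\[
 r_\theta=2^{-k},\qquad K_\theta=\conv\nabla\sigma(Q_\theta)+r_\theta^{\alpha/2}B ,
\]
and let $w_\theta$, $\Gamma_\theta$, $p_\theta$, $M_\theta$ be the objects associated to $K_\theta$. The tree is \emph{adapted to $\sigma$} if, for every node,
\begin{equation}\label{adapted}
 |\Gamma_\theta\zeta|\leq4d\,r_\theta\qquad\text{for all }\zeta\in Q_\theta-Q_\theta .
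\end{equation}
\end{defn}

The cells may overlap. The sets $K_\theta$ lie in $2B$ and decrease along each branch. By (\ref{john}) one has $\Gamma_\theta\gtrsim r_\theta^{\alpha/4}$. In an adapted tree it follows that
\begin{equation}\label{size}
 w_\theta(\zeta)\lesssim r_\theta,\qquad|\zeta|\lesssim r_\theta^{1-\alpha/4},\qquad|\zeta|^{1+\alpha}\lesssim r_\theta^{1+\alpha/2}\qquad(\zeta\in Q_\theta-Q_\theta).
\end{equation}
The cells of a branch $\omega=(\theta_k)_{k\geq0}$ therefore shrink to a point $\xi(\omega)$. Every point of $Q_\theta$ is of the form $\xi(\omega)$ for some branch through $\theta$.

The first bound in (\ref{size}) says that $\sigma$ is affine on $Q_\theta$ up to an error $O(r_\theta)$. The next proposition is the key to the paper: if the base points are well chosen, the relative errors are summable along \emph{every} branch.

\begin{prop}\label{propsum}
In a tree adapted to $\sigma$, one can choose points $\xi_\theta\in Q_\theta$ such that, for every branch $\omega=(\theta_k)$,
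\[
 \sum_{k\geq0}2^k\,w_{\theta_k}\big(\xi(\omega)-\xi_{\theta_k}\big)\leq C .
\]
\end{prop}
\begin{proof}
For $n\geq1$, put $\Phi_n(\theta)=\log\vol(K_\theta+4^{-n}B)$. For a branch $\omega=(\theta_k)$, put
\[
 S_k(\omega)=\sum_{n\geq1}2^{-n}\big(\Phi_n(\theta_k)-\Phi_n(\theta_{k+n})\big).
\]
The function $\Phi_n$ is nonincreasing along the branch, and its values lie in an interval of length $O(n)$. Hence all the terms are nonnegative and
\begin{equation}\label{sumS}
 \sum_{k\geq0}S_k(\omega)\lesssim\sum_{n\geq1}n^22^{-n}\lesssim1 .
\end{equation}
We claim that if two branches $\omega$, $\omega'$ pass through the same node $\theta$ of generation $k$, then, with $r=2^{-k}$,
\begin{equation}\label{pair}
 r^{-1}w_\theta\big(\xi(\omega')-\xi(\omega)\big)\lesssim S_k(\omega)+S_k(\omega')+r^{\alpha/4}.
\end{equation}
This implies the proposition. For each $\theta$, choose a branch $\omega_\theta$ through $\theta$ which minimizes $S_k$ up to an error $r$, and set $\xi_\theta=\xi(\omega_\theta)$. For any branch $\omega$ through $\theta$, (\ref{pair}) then gives $r^{-1}w_\theta(\xi(\omega)-\xi_\theta)\lesssim S_k(\omega)+r^{\alpha/4}$, which is summable by (\ref{sumS}).

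To prove (\ref{pair}), write $\xi=\xi(\omega)$, $\eta=\xi(\omega')$ and $\zeta=\eta-\xi$. Let $n_*$ be the largest integer such that $4^{-n_*}\geq r^{\alpha/2}$. For $1\leq n\leq n_*$, let $\tau$ and $\tau'$ be the nodes of generation $k+n$ of $\omega$ and $\omega'$.

\smallskip\noindent
$\bullet$ {\bf Separation of the gradients.} Let $q=\nabla\sigma(\xi_1)$ with $\xi_1\in Q_\tau$. Using (\ref{subgrad}) in $Q_\theta$, the mean value theorem in $Q_\tau$, and (\ref{size}), we get
\begin{align*}
 q\cdot(\eta-\xi_1)&\leq\sigma(\eta)-\sigma(\xi_1)+Cr^{1+\alpha/2},\\
 q\cdot(\xi_1-\xi)&\leq\sigma(\xi_1)-\sigma(\xi)+w_\tau(\xi_1-\xi)\leq\sigma(\xi_1)-\sigma(\xi)+C2^{-n}r .
\end{align*}
Add these inequalities, then exchange the roles of the two branches. This gives
\begin{equation}\label{sep}
\begin{aligned}
 q\cdot\zeta&\leq\sigma(\eta)-\sigma(\xi)+C2^{-n}r&&\text{for }q\in\conv\nabla\sigma(Q_\tau),\\
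 q\cdot\zeta&\geq\sigma(\eta)-\sigma(\xi)-C2^{-n}r&&\text{for }q\in\conv\nabla\sigma(Q_{\tau'}).
\end{aligned}
\end{equation}

\noindent
$\bullet$ {\bf Separation of the parallel bodies.} Write $\zeta=\zeta'+\zeta''$, where $\zeta'$ is the orthogonal projection of $\zeta$ on the eigenspaces of $\Gamma_\theta$ with eigenvalues larger than $2^{-n}$. By (\ref{adapted}) and (\ref{john}),
\begin{equation}\label{split}
 |\zeta'|\lesssim2^nr,\qquad w_\theta(\zeta'')\lesssim|\Gamma_\theta^2\zeta''|\lesssim2^{-n}r .
\end{equation}
The second bound allows us to replace $q\cdot\zeta$ by $q\cdot\zeta'+p_\theta\cdot\zeta''$ in (\ref{sep}). The first one then allows us to move $q$ by a vector of length at most $r_\tau^{\alpha/2}+4^{-n}\leq2\cdot4^{-n}$. With $c=\sigma(\eta)-\sigma(\xi)-p_\theta\cdot\zeta''$, we obtain
\[
 K_\tau+4^{-n}B\subset\{q\cdot\zeta'\leq c+C2^{-n}r\},\qquad
 K_{\tau'}+4^{-n}B\subset\{q\cdot\zeta'\geq c-C2^{-n}r\}.
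\]

\noindent
$\bullet$ {\bf Decrease of the volume.} Both bodies are contained in $L=K_\theta+4^{-n}B$. Suppose that both have volume at least $\frac23\vol L$. The slab $|q\cdot\zeta'-c|\leq C2^{-n}r$ then contains at least one third of $L$. By (\ref{slab}), $w_\theta(\zeta')\leq w_L(\zeta')\lesssim2^{-n}r$; this is also true if $\zeta'=0$. In view of (\ref{split}), there is thus a constant $C_1$ such that, for each $1\leq n\leq n_*$,
\[
 w_\theta(\zeta)\leq C_12^{-n}r\qquad\text{or}\qquad S_k(\omega)+S_k(\omega')\geq2^{-n}\log\tfrac32 .
\]
By (\ref{size}), we may assume that the first inequality holds for $n=0$. If it holds for $n=n_*$, then $w_\theta(\zeta)\lesssim r^{1+\alpha/4}$. Otherwise, let $n$ be the least integer for which it fails. Then $w_\theta(\zeta)\leq2C_12^{-n}r\lesssim r(S_k(\omega)+S_k(\omega'))$. This proves (\ref{pair}).
\end{proof}

\begin{rem}
For $\sigma(\xi)=|\xi_1|$, a cell meeting the hyperplane $\xi_1=0$ has size $r$ in the first direction and may be much longer in the others. Its base point should be taken on the hyperplane. A given frequency is then at distance $\sim r$ from the hyperplane for boundedly many dyadic $r$. Prop.~\ref{propsum} says that every convex function behaves in this way, without any description of its singular set.
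\end{rem}

\section{Operators}\label{sectoper}

This section is devoted to the following estimate for bounded frequencies.

\begin{prop}\label{proploc}
Let $\sigma$ satisfy (\ref{H}) and let $a$ be real and Lipschitz. For all $u\in\sch$ with $\Sp u\subset B$,
\[
 |\im(au,\sigma(D)u)|\lesssim|\nabla a|_\infty|u|_2^2 .
\]
\end{prop}

Fix a real $\chi\in C_0^\infty((-1,1)^d)$ such that $\sum_{n\in\Z^d}\chi(\cdot-n)^2=1$. Let $\kappa$ be the convolution kernel of $\chi(D)$, and put $\beta_0=(2\pi)^d|\kappa|^2$. This is an even Schwartz probability density with spectrum in $[-2,2]^d$. Since $\chi(D-t)f(x)=\int e^{it\cdot z}\kappa(z)f(x-z)\,dz$, Plancherel's theorem in $t$ gives
\begin{equation}\label{deco}
 \int_{\R^d}\big(\phi\,\chi(D-t)f,\chi(D-t)g\big)\,dt=\big((\beta_0*\phi)f,g\big)\qquad(\phi\in L^\infty;\ f,g\in L^2).
\end{equation}
Let $N=d+3$, and let $\beta$ be the probability density proportional to $\beta_0*\langle\cdot\rangle^{-2N}$. It is even, its spectrum lies in $[-2,2]^d$, and $\beta(y)\sim\langle y\rangle^{-2N}$.

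For a real function $b$, a vector $p$ and a symmetric matrix $M$, define
\begin{equation}\label{bellman}
 \cB(u,b;p,M)=\im\big(bu,(\sigma(D)-p\cdot D)u\big)-\int(M\nabla b\cdot\nabla b)\,|u|^2\,dx .
\end{equation}
An integration by parts shows that $|\im(bu,p\cdot Du)|=\frac12|\int(p\cdot\nabla b)|u|^2|$. Consequently, if $|\nabla b|_\infty\leq1$,
\begin{equation}\label{change}
 |\cB(u,b;p,M)-\cB(u,b;p',M')|\leq\big(|p-p'|+\|M-M'\|\big)|u|_2^2 .
\end{equation}
The next lemma describes the effect on $\cB$ of one subdivision of the frequencies.

\begin{lem}\label{lemstep}
Let $\sigma$ be real and continuous. Let $K$ be as in Prop.~\ref{propsel}, and write $\Gamma=\Gamma(K)$, $p=p(K)$, $M=M(K)$. Let $r>0$, and let $b$ be real and bounded, with $|\nabla b|_\infty\leq1$ and $\Sp b\subset\{|\Gamma\zeta|\leq4dr\}$. For $u\in\sch$ with compact spectrum, set
\[
 u_t=\chi(r^{-1}\Gamma D-t)u,\qquad b^+(x)=\int\beta(y)\,b(x-r^{-1}\Gamma y)\,dy .
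\]
Then, for every $\xi_0\in\R^d$, and with $\ell(\xi)=\sigma(\xi_0)+p\cdot(\xi-\xi_0)$,
\[
 \cB(u,b;p,M)\leq\int_{\R^d}\cB(u_t,b^+;p,M)\,dt+\frac C{r^2}\int\Big(|\sigma(\xi)-\ell(\xi)|^2+|\Gamma^{3/2}(\xi-\xi_0)|^2\Big)|\widehat u(\xi)|^2d\xi .
\]
\end{lem}
\begin{proof}
Since $(bu,u)$ is real, we may replace $p\cdot D$ by $\ell(D)$ in (\ref{bellman}). We use the variable $y$ defined by $x=r^{-1}\Gamma y$, so that $D_y=r^{-1}\Gamma D_x$. Let $(e_j)$ be an orthonormal basis with $\Gamma e_j=\gamma_je_j$, and write $\partial_j=e_j\cdot\nabla_y$. Recall that $0<\gamma_j\leq2$. Put
\[
 U(y)=r\,b(x),\qquad G(y)=(\nabla b)(x),\qquad F=MG\cdot G,\qquad f(y)=c\,e^{-i\xi_0\cdot x}u(x),
\]
where $c>0$ is chosen so that $|f|^2dy=|u|^2dx$. Then $\nabla U=\Gamma G$, $|G|\leq1$ and $\Sp G\subset4dB$. Moreover,
\begin{equation}\label{derf}
 \sum_j\gamma_j|\partial_jf|_2^2=r^{-2}\big|\Gamma^{3/2}(D-\xi_0)u\big|_2^2 .
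\end{equation}
Introduce the local variance
\[
 V(y):=\beta*F(y)-\big|M^{1/2}(\beta*G)(y)\big|^2=\min_{g\in\R^d}\int\beta(y-y')\big|M^{1/2}(G(y')-g)\big|^2dy' ,
\]
and put $\rho=\beta_0*\beta$. Replacing $b$ by $b^+$ replaces $U$ by $\beta*U$ and $F$ by $\beta*F-V$. By (\ref{deco}), we therefore have
\[
 \cB(u,b;p,M)-\int\cB(u_t,b^+;p,M)\,dt=I_1+I_2-I_3,
\]
where, regarding $U-\rho*U$ as a function of $x$ in the first term,
\begin{gather*}
 I_1=r^{-1}\im\big((U-\rho*U)u,(\sigma-\ell)(D)u\big),\\
 I_2=\int(\rho*F-F)|f|^2dy,\qquad I_3=\int(\beta_0*V)|f|^2dy .
\end{gather*}
We compare these terms with $X:=(\int V|f|^2dy)^{1/2}$.

\smallskip\noindent
$\bullet$ {\bf Pointwise bounds and control of $I_3$.} Since $\beta\sim\langle\cdot\rangle^{-2N}$, the second expression for $V$ gives
\begin{equation}\label{temp}
 V(y+z)\lesssim\langle z\rangle^{2N}V(y).
\end{equation}
In particular $\beta_0*V\gtrsim V$, so that $I_3\gtrsim X^2$.

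Fix $\kappa_1\in\sch$ such that convolution by $\kappa_1$ is the identity on functions with spectrum in $4dB$. For every constant $g$ one has $\partial_iG=\partial_i\kappa_1*(G-g)$. The Cauchy-Schwarz inequality and Prop.~\ref{propsel}.i give
\[
 |\Gamma^{1/2}\partial_iG|^2\lesssim|M^{1/2}\partial_iG|^2\lesssim V .
\]
Since $\partial_i\partial_jU=\gamma_j\,e_j\cdot\partial_iG$, it follows that $|\nabla\partial_jU|\lesssim\gamma_j^{1/2}V^{1/2}$. The other half of Prop.~\ref{propsel}.i gives
\[
 |\partial_jF|=2|G\cdot M\partial_jG|\lesssim|\Gamma\partial_jG|=|\nabla\partial_jU| .
\]
Together with (\ref{temp}), this yields
\begin{equation}\label{point}
 |\nabla\partial_jU(y+z)|+|\partial_jF(y+z)|\lesssim\gamma_j^{1/2}\langle z\rangle^NV(y)^{1/2}.
\end{equation}

\noindent
$\bullet$ {\bf Control of $I_1$.} The probability density $\rho$ is even, and $\int\rho(z)\langle z\rangle^{N+2}dz<\infty$. For $\phi=U$ or $\phi=F$, Taylor's formula reads
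\begin{equation}\label{taylor}
 (\rho*\phi-\phi)(y)=\sum_{i,j}\int\rho(z)(z\cdot e_i)(z\cdot e_j)\int_0^1(1-s)\,\partial_i\partial_j\phi(y+sz)\,ds\,dz .
\end{equation}
By (\ref{point}), $|\rho*U-U|\lesssim V^{1/2}$. Hence $|I_1|\lesssim X\,r^{-1}|(\sigma-\ell)(D)u|_2$.

\smallskip\noindent
$\bullet$ {\bf Control of $I_2$.} Consider one term of (\ref{taylor}) with $\phi=F$. By symmetry we may assume that $\gamma_j\leq\gamma_i$. We integrate by parts in the direction $e_i$ and use (\ref{point}):
\[
 \Big|\int\partial_i\partial_jF(y+sz)|f|^2dy\Big|\lesssim\langle z\rangle^N\gamma_j^{1/2}\int V^{1/2}|f|\,|\partial_if|\,dy\leq\langle z\rangle^NX\,\gamma_i^{1/2}|\partial_if|_2 .
\]
By (\ref{derf}), $|I_2|\lesssim X\,r^{-1}|\Gamma^{3/2}(D-\xi_0)u|_2$.

\smallskip
Young's inequality now allows us to absorb the factors $X$ in $I_3$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{proploc}]
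After mollifying $\sigma$ and truncating $a$, we may assume that $\sigma\in C^1$ and that $a$ is bounded. We also normalize $\sigma(0)=0$ and $|\nabla a|_\infty\leq1$. Since $a$ can be changed into $-a$, it suffices to bound $\im(au,\sigma(D)u)$ from above.

\smallskip\noindent
$\bullet$ {\bf Construction of the tree.} We build a tree adapted to $\sigma$. Each node also carries a function $u_\theta\in\sch$, possibly zero, and a bounded real function $b_\theta$, such that
\begin{equation}\label{invar}
 \Sp u_\theta\subset Q_\theta,\quad|b_\theta|_\infty\leq|a|_\infty,\quad|\nabla b_\theta|_\infty\leq1,\quad\Sp b_\theta\subset\{|\Gamma_\theta\zeta|\leq4dr_\theta\}.
\end{equation}
We write $\cB_\theta=\cB(u_\theta,b_\theta;p_\theta,M_\theta)$. At the root $o$, take $Q_o=B$, $u_o=u$ and $b_o=\beta*a$. Then (\ref{adapted}) and (\ref{invar}) hold because $\|\Gamma_o\|\leq2$. Since $|a-b_o|_\infty\lesssim1$ and $|\sigma|\leq1$ on $B$, inequality (\ref{change}) with $p'=0$ and $M'=0$ gives
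\begin{equation}\label{root}
 \im(au,\sigma(D)u)\leq\cB_o+C|u|_2^2 .
\end{equation}

Suppose that $\theta$ has been constructed. Define $(u_\theta)_t$ and $b_\theta^+$ as in Lemma~\ref{lemstep}, with $K=K_\theta$ and $r=r_\theta$. By periodization, there is $t_\theta\in[0,1]^d$ such that
\begin{equation}\label{shift}
 \int_{\R^d}\cB\big((u_\theta)_t,b_\theta^+;p_\theta,M_\theta\big)\,dt\leq\sum_{n\in\Z^d}\cB\big((u_\theta)_{t_\theta+n},b_\theta^+;p_\theta,M_\theta\big).
\end{equation}
We create one child $\theta'$ for each $n\in\Z^d$ such that
\[
 Q_{\theta'}:=\{\xi\in Q_\theta:\ r_\theta^{-1}\Gamma_\theta\xi-t_\theta-n\in[-1,1]^d\}
\]
is nonempty, and we set $u_{\theta'}=(u_\theta)_{t_\theta+n}$ and $b_{\theta'}=b_\theta^+$. These cells are compact, convex and finite in number, and they cover $Q_\theta$. If $\zeta$ belongs to $Q_{\theta'}-Q_{\theta'}$ or to $\Sp b_{\theta'}$, then $|\Gamma_\theta\zeta|\leq2\sqrt d\,r_\theta$. By (\ref{mono}), $|\Gamma_{\theta'}\zeta|\leq4d^{3/4}r_{\theta'}$. Thus (\ref{adapted}) and (\ref{invar}) hold at $\theta'$. Moreover,
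\begin{equation}\label{mass}
 |\widehat{u_\theta}(\xi)|^2=\sum_{\theta'\text{ child of }\theta}|\widehat{u_{\theta'}}(\xi)|^2\qquad\text{for all }\xi .
\end{equation}

\noindent
$\bullet$ {\bf One generation.} The construction did not involve the point $\xi_0$ of Lemma~\ref{lemstep}. Now that the whole tree is built, we take for $\xi_0$ the point $\xi_\theta$ given by Prop.~\ref{propsum}. Let $\xi\in Q_\theta$ and $\zeta=\xi-\xi_\theta$. Since $p_\theta\in K_\theta$, the mean value theorem gives $|\sigma(\xi)-\ell(\xi)|\leq w_\theta(\zeta)$. Also $|\Gamma_\theta^{3/2}\zeta|^2\leq|\Gamma_\theta\zeta|\,|\Gamma_\theta^2\zeta|$. By (\ref{john}), (\ref{adapted}) and (\ref{size}),
\[
 |\sigma(\xi)-\ell(\xi)|^2+|\Gamma_\theta^{3/2}\zeta|^2\lesssim r_\theta\,w_\theta(\zeta).
\]
Combining Lemma~\ref{lemstep} with (\ref{shift}), (\ref{change}) and (\ref{mass}), we obtain
\begin{equation}\label{gen}
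 \cB_\theta\leq\sum_{\theta'\text{ child of }\theta}\Big(\cB_{\theta'}+C\int c_{\theta,\theta'}(\xi)|\widehat{u_{\theta'}}(\xi)|^2d\xi\Big),
\end{equation}
where
\[
 c_{\theta,\theta'}(\xi)=r_\theta^{-1}w_\theta(\xi-\xi_\theta)+|p_\theta-p_{\theta'}|+\|M_\theta-M_{\theta'}\| .
\]

\noindent
$\bullet$ {\bf Summation.} Let $T_n$ be the set of nodes of generation $n$. For $\theta\in T_n$, let $o=\theta_0,\dots,\theta_n=\theta$ be the path leading to $\theta$. Iterating (\ref{gen}) and (\ref{mass}) gives
\[
 \cB_o\leq\sum_{\theta\in T_n}\cB_\theta+C\sum_{\theta\in T_n}\int_{Q_\theta}\Big(\sum_{k<n}c_{\theta_k,\theta_{k+1}}(\xi)\Big)|\widehat{u_\theta}(\xi)|^2d\xi .
\]
Each $\xi\in Q_\theta$ is the limit point of a branch through $\theta$. The inner sum is therefore bounded, by Props.~\ref{propsel}.ii and~\ref{propsum}. Since $\sum_{T_n}|u_\theta|_2^2=|u|_2^2$, the last term is at most $C|u|_2^2$.

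Finally, $M_\theta\geq0$, and $|\sigma-\ell|\lesssim2^{-n}$ on $Q_\theta$ for $\theta\in T_n$. Hence $\sum_{T_n}\cB_\theta\leq C2^{-n}|a|_\infty|u|_2^2$. Letting $n\to\infty$, we get $\cB_o\leq C|u|_2^2$, and we conclude by (\ref{root}).
\end{proof}

\section{Commutator estimates}\label{sectcomm}

For $R>0$, we write
\begin{equation}\label{scaling}
 \sigma_R(\xi)=R^{-1}\sigma(R\xi),\qquad a_R(x)=R\,a(x/R).
\end{equation}
These dilations preserve the Lipschitz constants, and $[\sigma_R(D),a_R]$ is unitarily equivalent to $[\sigma(D),a]$.

\subsection{Convex symbols}

\begin{theo}\label{thconv}
For every $d\geq1$ there is a constant $C_d$ with the following property. If $\sigma:\R^d\to\R$ is convex and Lipschitz and $a:\R^d\to\R$ is Lipschitz, then $[\sigma(D),a]$ extends to a bounded operator on $L^2(\R^d)$, and
\[
 |\{\sigma,a\}|_{L^\infty(\R^{2d})}\leq\big\|[\sigma(D),a]\big\|\leq C_d\,|\{\sigma,a\}|_{L^\infty(\R^{2d})}.
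\]
\end{theo}
\begin{proof}
$\bullet$ {\bf Upper bound.} If $|\nabla\sigma|_\infty\leq1$, all the symbols $\sigma_R$ satisfy (\ref{H}) with $\alpha=1$. By (\ref{scaling}), the estimate of Prop.~\ref{proploc} then holds for all $u\in\sch$ with compact spectrum. These are dense in $\sch$ and the form is skew-Hermitian, so
\begin{equation}\label{lipbound}
 \big\|[\sigma(D),a]\big\|\leq C_d|\nabla\sigma|_\infty|\nabla a|_\infty .
\end{equation}
Let $P=|\{\sigma,a\}|_\infty$, and let $L$ be the closed convex hull of the essential ranges of $\nabla\sigma$ and $-\nabla\sigma$. A linear change of the variable $x$, with the dual change of $\xi$, alters neither $P$ nor the norm of the commutator. By John's theorem, we may assume that $L$ spans $\R^n\times\{0\}$, and that it lies between the balls of radii $1$ and $\sqrt n$ of this subspace. The case $n=0$ is trivial.

Write $x=(x',x'')$ with $x'\in\R^n$. Then $\sigma$ depends only on $\xi'$, $|\nabla\sigma|_\infty\leq\sqrt n$, and $|\nabla_{x'}a|_\infty\leq P$. It remains to apply (\ref{lipbound}) in $\R^n$ for each fixed $x''$.

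\smallskip\noindent
$\bullet$ {\bf Lower bound.} Let $x_0$ be a point of differentiability of $a$, and put $e=\nabla a(x_0)$. We may assume that $x_0=0$ and $a(0)=\sigma(0)=0$. As $R\to\infty$, $a_R$ tends to $e\cdot x$, and $\sigma_R$ increases to a Lipschitz function $\sigma_\infty$. The limit commutator is the Fourier multiplier $-i\,e\cdot\nabla\sigma_\infty(D)$. By lower semicontinuity, $|e\cdot\nabla\sigma_\infty|_\infty\leq\|[\sigma(D),a]\|$. At each point $\xi$ of differentiability of $\sigma$, convexity now gives
\[
 \pm e\cdot\nabla\sigma(\xi)\leq\lim_{R\to\infty}\frac{\sigma(\xi\pm Re)-\sigma(\xi)}R=\sigma_\infty(\pm e)\leq\big\|[\sigma(D),a]\big\| .\qedhere
\]
\end{proof}

\begin{exam}
Let $\sigma$ be a norm on $\R^d$. Then $\|[\sigma(D),a]\|\sim|\sigma(\nabla a)|_\infty$, with constants independent of the norm.
\end{exam}

Calder\'on's theorem can also be read as saying that the commutator of the projection onto positive frequencies gains one derivative. This form of it extends to all convex sets.

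\begin{cor}\label{corproj}
Let $\Omega\neq\R^d$ be a nonempty open convex set, and let $\varrho(\xi)=\operatorname{dist}(\xi,\partial\Omega)$. For all bounded Lipschitz $a$ and all $u\in\sch$,
\[
 \big|[{\bf 1}_\Omega(D),a]\,\varrho(D)u\big|_2\leq C_d|\nabla a|_\infty|u|_2 .
\]
\end{cor}
\begin{proof}
Let $\sigma$ be the signed distance to $\partial\Omega$, negative in $\Omega$. Both $\sigma$ and $\sigma_+=\max(\sigma,0)$ are convex and $1$-Lipschitz. One has $\varrho=2\sigma_+-\sigma$ and ${\bf 1}_\Omega\varrho=\sigma_+-\sigma$. It suffices to apply (\ref{lipbound}) to the right-hand side of
\[
 [{\bf 1}_\Omega(D),a]\varrho(D)=[({\bf 1}_\Omega\varrho)(D),a]-{\bf 1}_\Omega(D)[\varrho(D),a].\qedhere
\]
\end{proof}

\begin{rem}
When $\Omega$ is a cone containing no line, ${\bf 1}_\Omega(D)$ is the Cauchy-Szeg\H{o} projection of the tube domain over the dual cone. Cor.~\ref{corproj} thus gives a commutator theorem for all these domains, with a constant independent of the cone.
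\end{rem}

\subsection{Estimates of Kato-Ponce and Calder\'on-Coifman-Meyer type}

\begin{theo}\label{thsemi}
Let $m\in\R$, $0<\alpha\leq1$, $\sigma\in\cC^m_\alpha$ and $u\in\sch$.\\
{\bf i.} If $m=1$ and $a$ is Lipschitz, then
\[
 \big|[\sigma(D),a]u\big|_2\lesssim\|\sigma\|_{1,\alpha}|\nabla a|_\infty|u|_2 .
\]
{\bf ii.} If $m>0$ and $a\in H^\infty(\R^d)$, then
\[
 \big|[\sigma(D),a]u\big|_2\lesssim\|\sigma\|_{m,\alpha}\big(|\nabla a|_\infty|u|_{H^{m-1}}+|a|_{H^m}|u|_\infty\big).
\]
{\bf iii.} If $t_0>d/2$, if $s$ and $s+m$ belong to $(-t_0,t_0+1]$, and if $a\in H^\infty(\R^d)$, then
\[
 \big|[\sigma(D),a]u\big|_{H^s}\lesssim\|\sigma\|_{m,\alpha}|\nabla a|_{H^{t_0}}|u|_{H^{s+m-1}} .
\]
\end{theo}
\begin{proof}
By linearity, we may assume that $a$ and $\sigma$ are real and that $N^m_\alpha(\sigma)\leq1$.

\smallskip\noindent
{\bf i.} Take $|\nabla a|_\infty\leq1$ and $v\in\sch$. Write $T=[\sigma(D),a]$, $u_j=\varphi_j(D)u$ and $v_j=\varphi_j(D)v$.

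\noindent
$\bullet$ {\bf Comparable frequencies.} Fix $j$, and put $\tau=\sigma\sum_{|k-j|\leq4}\varphi_k$ and $R=2^{j+5}$. By Lemma~\ref{lemprod}, $N^1_\alpha(\tau)\lesssim1$. Moreover $\jx\sim R$ on the support of $\tau$. Hence $|\nabla\tau_R|_\infty\lesssim1$, and $\delta^2_\zeta\tau_R\geq-C|\zeta|^{1+\alpha}$ when $|\zeta|$ is smaller than a fixed constant. For larger $\zeta$, the same inequality follows from the Lipschitz bound. A fixed multiple of $\tau_R$ therefore satisfies (\ref{H}). For $|k-j|\leq3$, one has $\tau=\sigma$ on the spectra of $u_k$ and $v_j$. Prop.~\ref{proploc} and polarization give $|(Tu_k,v_j)|\lesssim|u_k|_2|v_j|_2$. The sum of these terms is $O(|u|_2|v|_2)$.

\noindent
$\bullet$ {\bf Separated frequencies.} By skew-symmetry, it suffices to treat the terms with $k\leq j-4$. For $j\geq3$, put $U_j=\sum_{k\leq j-4}u_k=\psi(2^{3-j}D)u$. In $(TU_j,v_j)$, one may replace $a$ by $a_j=\sum_{|k-j|\leq2}\varphi_k(D)a$. One has $2^ja_j=\vartheta(2^{-j}D)\cdot\nabla a$ for a fixed $\vartheta\in C_0^\infty(\R^d\setminus\{0\})^d$. Therefore
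\[
 |(TU_j,v_j)|\lesssim\big(2^j|a_jU_j|_2+2^{-j}|\Lambda U_j|_2\big)|v_j|_2 .
\]
The first factor has $\ell^2$ norm $O(|u|_2)$, by (\ref{carleson}) and Plancherel's theorem. This proves i.

\smallskip\noindent
{\bf ii.} Put $\sigma_0=\jx^{-m}\sigma$. Then
\begin{equation}\label{reduce}
 [\sigma(D),a]=\sigma_0(D)[\Lambda^m,a]+E\Lambda^{m-1},\qquad E=[\sigma_0(D)\Lambda,a]-\sigma_0(D)[\Lambda,a].
\end{equation}
By i and Lemma~\ref{lemprod}, $\|E\|\lesssim|\nabla a|_\infty$. We are thus reduced to (\ref{kp}) for the operator $\Lambda^m$, which is the original estimate of \cite{KP}.

\smallskip\noindent
{\bf iii.} Write
\[
 \Lambda^s[\sigma(D),a]=[\Lambda^s\sigma(D),a]-[\Lambda^s,a]\sigma(D),
\]
and apply (\ref{reduce}) to the symbol $\jx^s\sigma$, which has order $s+m$. Since $|\nabla a|_\infty\lesssim|\nabla a|_{H^{t_0}}$, it remains to use the estimate
\[
 \big|[\Lambda^\nu,a]f\big|_2\lesssim|\nabla a|_{H^{t_0}}|f|_{H^{\nu-1}}\qquad(-t_0<\nu\leq t_0+1)
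\]
with $\nu=s$ and $\nu=s+m$. It is the case $n=s=0$ of \cite[Th.~6.ii]{Lannes}.
\end{proof}

\begin{rem}
{\bf i.} In \cite{Lannes}, singularities of the symbol are allowed only near the origin. Here it may have corners along a dense family of curved hypersurfaces. On the other hand, we obtain the Kato-Ponce estimate only in its original $L^2$ form, and we do not treat the higher order expansions of \cite{Lannes}.\\
{\bf ii.} The $L^2$ estimates extend to symbols $\Sigma(v(x),\xi)$ with $v\in L^\infty(\R^d)^n$, provided that $\Sigma\in C^\infty(\R^n,\cC^m_\alpha)$. The constant then depends on $\Sigma$ and $|v|_\infty$. Indeed, the Sobolev embedding in the parameter gives
\[
 \big|[\Sigma(v(x),D),a]u(x)\big|\leq C_n\sum_{|\beta|\leq n}\int_{|z|\leq|v|_\infty+1}\big|[\partial_z^\beta\Sigma(z,D),a]u(x)\big|\,dz ,
\]
and one concludes by Minkowski's inequality.
\end{rem}

\subsection{Optimality}

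\begin{prop}\label{propopt}
{\bf i.} Let $d\geq2$, $1<q<\infty$ and $q\neq2$. There are a convex Lipschitz symbol $\sigma$ and a linear function $a$ such that $[\sigma(D),a]$ is unbounded on $L^q(\R^d)$.\\
{\bf ii.} There are a real compactly supported $\sigma\in C^1(\R^d)$ and a Lipschitz function $a$ such that $[\sigma(D),a]$ is unbounded on $L^2(\R^d)$. Given $1\leq q<d$, one can require in addition that $\sigma\in W^{2,q}(\R^d)$.
\end{prop}
\begin{proof}
For i, take $\sigma=(|\xi|-1)_+$. Then $[\sigma(D),x_j]=-i\,\partial_j\sigma(D)$ and $\sum_j\xi_j|\xi|^{-1}\partial_j\sigma=1-{\bf 1}_B$. If all these commutators were bounded on $L^q$, the ball multiplier would be bounded too, contrary to Fefferman's theorem \cite{Fefferman}. Point ii is proved in Appendix~\ref{appex}.
\end{proof}

\begin{rem}
The first assertion of ii follows from Frank's counterexample \cite{Frank}. It shows that Th.~\ref{thsemi}.i is false for $\alpha=0$. The second assertion shows that, for $d\geq2$, Th.~\ref{thconv} is not a consequence of the fact that the Hessian of a convex function is a measure.
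\end{rem}

\appendix

\section{Proof of Prop.~\ref{propsel}}\label{appsel}

Let $Z$ be a standard Gaussian vector in $\R^d$. For a compact convex set $L$, one has $\nabla h_L(Z)\in L$ almost surely. Set
\[
 p(L)=\E[\nabla h_L(Z)]=\E[h_L(Z)Z],\qquad H(L)=\E[\nabla h_L(Z)\otimes Z]=\E[h_L(Z)(Z\otimes Z-I)] .
\]
In each case the two expressions agree by Gaussian integration by parts. Thus $p(L)\in L$ is the Steiner point, and $H(L)$ is symmetric. We define
\[
 M(K)=\int_0^4H(L_z)\,z^{-3/2}dz,\qquad L_z=(K-K)\cap zB .
\]
The integral converges because $\|H(L_z)\|\lesssim z$.

\smallskip\noindent
$\bullet$ {\bf Bounded variation.} If $L'\subset L$, then $h_{L'}\leq h_L$, so that
\[
 |p(L)-p(L')|+\|H(L)-H(L')\|\leq2\,\E\big[(h_L-h_{L'})(Z)(1+|Z|^2)\big].
\]
Along a decreasing sequence of subsets of $zB$, the right-hand side telescopes and its sum is $O(z)$. We apply this to the sets $K_k$ and to the sets $(K_k-K_k)\cap zB$. Since $\int_0^4z^{-1/2}dz<\infty$, point ii follows.

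\smallskip\noindent
$\bullet$ {\bf Upper bound.} Write $M=M(K)$ and $\Gamma=\Gamma(K)$. Let $(e_j)$ be an orthonormal basis with $\Gamma e_j=\gamma_je_j$ and $2\geq\gamma_1\geq\dots\geq\gamma_d>0$. Since $L_z$ is symmetric, (\ref{john}) gives
\[
 |H(L_z)e_j|=\big|\E[(\nabla h_{L_z}(Z)\cdot e_j)Z]\big|\lesssim h_{L_z}(e_j)\lesssim\min(z,\gamma_j^2).
\]
Integrating in $z$, we get $|Me_j|\lesssim\gamma_j$. Hence $|M\zeta|\lesssim|\Gamma\zeta|$.

\smallskip\noindent
$\bullet$ {\bf Lower bound.} For a unit vector $e$, write $Z=te+Z'$ with $Z'\perp e$, and put $g(t)=h_{L_z}(te+Z')$. This function is convex, so
\[
 H(L_z)e\cdot e=\E\int_0^\infty t\big(g'(t)-g'(-t)\big)\frac{e^{-t^2/2}}{\sqrt{2\pi}}\,dt
\]
has a nonnegative integrand. Suppose that $\pm ze\in L_z$. Then $g(\pm1)\geq z$, while $g(0)\leq z/2$ on the event $|Z'|\leq\frac12$. On this event, $g'(t)-g'(-t)\geq z$ for $t>1$. Hence $H(L_z)e\cdot e\gtrsim z$.

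Since $\Gamma^2B\subset K-K$, this applies to every unit vector $e$ in the span of $e_1,\dots,e_j$ and every $z\leq\gamma_j^2$. For such $e$, it follows that $Me\cdot e\gtrsim\gamma_j$. By the min-max principle, $\det M\gtrsim\det\Gamma$. The matrix $M\Gamma^{-1}$ is thus bounded and has determinant bounded from below, so its inverse is bounded. This means that $\Gamma^2\leq CM^2$. Taking square roots gives $\Gamma\leq CM$, which completes the proof of i.\qed

\section{Proof of Prop.~\ref{propopt}.ii}\label{appex}

Call a triple $(\sigma,a,u)$ of functions in $C_0^\infty(\R^d)$ \emph{admissible} if $\sigma$ and $a$ are real and $1$-Lipschitz, $u\neq0$, and $\nabla a=0$ near the support of $u$. Put
\[
 J(\sigma,a,u)=\im(au,\sigma(D)u)/|u|_2^2 .
\]
We show that $J$ can always be increased by a fixed amount. Fix the following objects:
\begin{itemize}
\item a real $1$-Lipschitz function $\mu\in C_0^\infty(\{|\xi|<\frac12\})$, equal to a constant $c>0$ near $0$;
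\item a smooth real $2\pi$-periodic function $b$ with $|b'|\leq\frac12$, equal to $0$ near $0$ and to $1$ near $\pi$;
\item a smooth $2\pi$-periodic function $P=P_0+iP_1$ such that $|P|^2$ has mean $1$, where $P_0,P_1\geq0$ are nonzero and $P_l$ is supported in the interior of $\{b=l\}$.
\end{itemize}
Let $c_n$ be the Fourier coefficients of $P$. Write $c_0=m_0+im_1$, so that $m_0,m_1>0$ and $bP$ has mean $im_1$.

Given an admissible triple, choose $\phi\in C_0^\infty$ with $0\leq\phi\leq1$, equal to $1$ near the support of $u$ and supported in the interior of $\{\nabla a=0\}$. Let $e_1$ be the first coordinate vector. For an integer $n_0$ and a large $\lambda$, set
\[
 \widetilde\sigma(\xi)=\sum_{|n|\leq n_0}\sigma(\xi-n\lambda e_1)+\lambda\mu(\xi/\lambda),\qquad
 \widetilde a=a+\lambda^{-1}\phi\,b(\lambda x_1),\qquad\widetilde u=P(\lambda x_1)u .
\]
For large $\lambda$, the gradients of the terms of $\widetilde\sigma$ have disjoint supports, and so do those of the terms of $\widetilde a$. The new triple is then admissible.

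If $|\xi|/\lambda$ is smaller than a fixed constant and $\lambda$ is large, then $\widetilde\sigma(\xi+n\lambda e_1)={\bf 1}_{|n|\leq n_0}\sigma(\xi)+{\bf 1}_{n=0}\lambda c$ for all $n$. Since $\widehat u$ and $(c_n)$ decrease rapidly,
\[
 \widetilde\sigma(D)\widetilde u=\sum_{|n|\leq n_0}c_ne^{in\lambda x_1}\sigma(D)u+\lambda c\,c_0u+o(1)\quad\text{in }L^2\qquad(\lambda\to\infty).
\]
We pair this with $\widetilde a\widetilde u=aP(\lambda x_1)u+\lambda^{-1}(bP)(\lambda x_1)u$. The oscillatory integrals are $O(\lambda^{-\infty})$. The only large term is $\lambda c|c_0|^2\int a|u|^2$, which is real. Since $|\widetilde u|_2\to|u|_2$, we obtain
\[
 \lim_{\lambda\to\infty}J(\widetilde\sigma,\widetilde a,\widetilde u)=J(\sigma,a,u)\sum_{|n|\leq n_0}|c_n|^2+c\,m_0m_1 .
\]
Taking first $n_0$ and then $\lambda$ large, we increase $J$ by at least $c\,m_0m_1/2$. Starting from $\sigma=a=0$, we thus reach arbitrarily large values of $J$.

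Now apply the dilation (\ref{scaling}) to the last triple, with $R=(n_0+1)\lambda$. The symbol $\widetilde\sigma_R$ is $1$-Lipschitz and supported in $B$. If $q<d$, then as $\lambda\to\infty$,
\[
 |\nabla^2\widetilde\sigma_R|_{L^q}^q=(n_0+1)^{q-d}|\nabla^2\mu|_{L^q}^q+o(1).
\]
Let $\mathcal X$ be the Banach space of real $C^1$ functions supported in $B$, intersected with $W^{2,q}$ if $q<d$ is given. Let $\mathcal Y$ be the space of real Lipschitz functions modulo constants. We have shown that $\|[\sigma(D),a]\|$ is unbounded on a bounded subset of $\mathcal X\times\mathcal Y$. This norm is a supremum of moduli of continuous bilinear forms. By the uniform boundedness principle, applied in each variable, it is infinite for some pair $(\sigma,a)$.\qed

\end{document}
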